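\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\htp}{\operatorname{ht}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}

\title{The Factorial Locus of an Excellent Ring}
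\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be an excellent ring. We show that the primes at which $R$ is a
unique factorization domain form an open subset of $\Spec R$, and that the
same holds for $\mathbb Q$-factoriality. This was known for varieties and
for schemes that admit a resolution of singularities. We also show that Weil
divisors modulo Cartier divisors form a finitely generated group on every
excellent normal Cohen--Macaulay scheme with rational singularities in
codimension two. This answers Polstra's question on the class groups of
$F$-rational and strongly $F$-regular rings. Both proofs restrict a divisor
class to a generic hypersurface and lift its triviality back.
\end{abstract}

\maketitle

\section{Introduction}

Given a property of local rings, one wants to know whether it spreads from a
point of a Noetherian scheme to a neighborhood. Nagata studied this question
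for regularity in 1959 \cite{Nagata}. Grothendieck then showed that the
regular, normal and Cohen--Macaulay loci of an excellent scheme are open
\cite[IV, \S7.8]{EGA}; Hochster's examples show that such statements fail
for arbitrary Noetherian rings \cite{Hochster}. The property of being a
unique factorization domain (UFD) is not covered by this theory. It can be
lost under completion and under \'etale extension, and it is a condition on
all divisors at once. Each Weil divisor fails to be Cartier on a closed set,
but the local class groups may be uncountable, and there is no formal reason
for the union of these closed sets to be closed.

Two general results are available. In 1984 Bingener and Flenner proved that
the factorial and $\mathbb Q$-factorial loci of an excellent normal scheme
are open, provided that the scheme admits a resolution of singularities
\cite{BF}; see the account in the introduction of \cite{BGS}. Boissi\`ere,
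Gabber and Serman obtained the same conclusion for every variety over an
algebraically closed field, by using the Albanese variety of a projective
compactification \cite{BGS}. A general excellent scheme has no such
compactification, and resolution is unknown for it beyond dimension three.
To our knowledge the question has remained open in this generality, already
for complete local rings of positive or mixed characteristic.

The following theorem settles it.

\begin{theorem}\label{thm:open}
Let $R$ be an excellent ring. The set of primes $\fp$ such that $R_\fp$ is a
UFD is open in $\Spec R$. So is the set of primes $\fp$ such that $R_\fp$ is
normal with torsion divisor class group.
\end{theorem}

We deduce this from a finiteness statement. A \emph{non-Cartier center} of a
normal scheme is a generic point of the non-Cartier locus of some Weil
divisor.

\begin{theorem}\label{thm:centers}
A Noetherian excellent normal scheme has only finitely many non-Cartier
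centers.
\end{theorem}

For geometrically normal varieties this is due to Boissi\`ere, Gabber and
Serman; see \cite[Theorem~137]{KollarWhat}, whose terminology we follow.

Our last result concerns the size of the class group. Kawamata proved that
Weil divisors modulo Cartier divisors have finite rank on a complex variety
with rational singularities \cite[\S1]{Kawamata}. In characteristic $p$,
Polstra showed that the class group of an $F$-finite strongly $F$-regular
local ring has finite torsion subgroup. He asked whether this class group is
finitely generated, and whether the class group of an $F$-finite
$F$-rational local ring at least has finite rank
\cite[Corollary~3.3 and Question~1]{Polstra}. Carvajal-Rojas and St\"abler
\cite{CRS} treated dimension three with perfect residue field, using
Boutot's local Picard scheme \cite{Boutot}.

\begin{theorem}\label{thm:fg}
Let $X$ be a Noetherian excellent normal Cohen--Macaulay scheme whose local
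rings of dimension two have rational singularities. Then $\Cl(X)/\Pic(X)$ is
a finitely generated abelian group.
\end{theorem}

An $F$-finite $F$-rational ring $R$ satisfies these hypotheses, by
\cite[Theorem~4.2]{HH} and \cite[Theorem~3.1]{Smith}. If $R$ is local, then
$\Pic(R)=0$, so $\Cl(R)$ is finitely generated. This answers both parts of
Polstra's question, in every dimension and for every residue field. The
theorem also applies in mixed characteristic, and it bounds the indices of
all $\mathbb Q$-Cartier Weil divisors on $X$. Normal cones over a complex
elliptic curve and over a complex abelian surface show that neither the
rationality nor the Cohen--Macaulay hypothesis can be omitted.

The strategy comes from the solution of the Noetherian case of Bayart's
question by Tran, Nguyen, Nguyen, Vo and Nguyen \cite{TNNVN}. They move a
prime section into good position for a given reflexive module, and then lift
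freeness from the section by a vanishing statement and Nakayama's lemma. The
lifting step is a relative of the local Lefschetz theorems of
\cite[XI, 3.16]{SGA2}, \cite{BdJ} and \cite{KollarMaps}. We must treat all
modules at once, so we use the generic section $z=\sum a_it_i$, where the
$a_i$ generate a prime ideal and the $t_i$ are indeterminates. This reduces
Theorem~\ref{thm:centers} to codimension two and Theorem~\ref{thm:fg} to
dimension three, where resolutions exist. In Theorem~\ref{thm:centers} the
depth needed for the vanishing is absent, and we compensate by thickening
the section. Section~2 studies line bundles on thickenings, Section~3 proves
Theorems~\ref{thm:open} and~\ref{thm:centers}, and Section~4 proves
Theorem~\ref{thm:fg}.

\section{Line bundles and thickenings}

All rings are commutative, and a finite module is a finitely generated one.
On a Noetherian normal domain we identify divisor classes with rank-one
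reflexive modules. Every line bundle on a nonempty open subset of the
spectrum extends to such a module, and the module is free if it is trivial
outside a closed set of codimension at least two.

We start with two standard ways of recognizing a trivial line bundle.

\begin{lemma}[Tests for triviality]\label{lem:tests}
Let $(S,\fm)$ be a Noetherian local ring, let $W$ be a separated $S$-scheme
of finite type, and let $L\in\Pic(W)$. Then $L$ is trivial in each of the
following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H^0(W,\cO_W)$ is finite over $S$, and $L$ becomes trivial after a
faithfully flat extension $S\to S'$;
\item $W$ is proper over $S$, and $L$ is trivial on
$W_j=W\otimes_SS/\fm^j$ for every $j\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), put $\Gamma=H^0(W,\cO_W)$ and $M=H^0(W,L)$. By flat base change
and faithfully flat descent, $M$ is an invertible $\Gamma$-module and
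$M\otimes_\Gamma\cO_W\to L$ is an isomorphism. As $\Gamma$ is semilocal, $M$
is free.

In case (ii), the modules $H^0(W_j,L)$ have finite length and so satisfy the
Mittag-Leffler condition. By the theorem on formal functions
\cite[III, 4.1.5]{EGA}, the modules $H^0(W,L)$ and $H^0(W_j,L)$ therefore
have the same image in $H^0(W_1,L)$ for large $j$. Hence some global section
generates $L$ along the closed fiber. By properness it generates $L$
everywhere.
\end{proof}

For the rest of this section, $A$ is a Noetherian ring and $\fp$ is a prime
of $A$. A statement holds \emph{for general $\fq$} if there is an
$h\in A\setminus\fp$ such that it holds for all primes $\fq\supseteq\fp$
with $h\notin\fq$. In proving such a statement we may \emph{shrink} $A$,
that is, invert an element outside $\fp$. For an $A$-scheme $W$, write
$W_\fq=W\otimes_AA_\fq$. We say that $\fp$ \emph{controls} $W$ if
\[
 \Pic(W_\fq)\longrightarrow\Pic(W_\fp)
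 \quad\text{is injective for general }\fq.
\]

The analogous property of modules is easy to check. If an $A$-module $N$
has finitely many associated primes, then
\begin{equation}\label{eq:inject}
 N_\fq\longrightarrow N_\fp
 \quad\text{is injective for general }\fq.
\end{equation}
To see this, take $h\notin\fp$ in every associated prime of $N$ that is not
contained in $\fp$. If $h\notin\fq$, the kernel has no associated prime.

Call $N$ \emph{admissible} if each of its elements is killed by a power of
$\fp$ and $\Hom_A(A/\fp,N)$ is finite. Then
$\Ass N=\Ass\Hom_A(A/\fp,N)$ is finite, so \eqref{eq:inject} holds. The
quotient of $N$ by a finite submodule $N'$ is again admissible, because
$\Ext^1_A(A/\fp,N')$ is finite.

The next lemma is a multiplicative form of \eqref{eq:inject}. For a
derivation $\partial$ and a unit $u$, put $\dlog u=u^{-1}\partial u$. The
use of logarithmic derivatives to compute divisor classes goes back to
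Samuel \cite{Samuel}.

\begin{lemma}[Logarithmic derivatives]\label{lem:dlog}
Let $\Gamma$ be a finite $A$-algebra, let $N$ be a $\Gamma$-module that is
admissible over $A$, and let $\partial\colon\Gamma\to N$ be an $A$-linear
derivation. For general $\fq$, the map
\[
 N_\fq/\dlog\Gamma_\fq^\times\longrightarrow N_\fp/\dlog\Gamma_\fp^\times
\]
is injective.
\end{lemma}

\begin{proof}
The submodule $N'=\Gamma\,\partial(\Gamma)$ is finite over $A$, and
$N'_\fp$ contains $\dlog\Gamma_\fp^\times$. By \eqref{eq:inject} for $N/N'$,
we may replace $N$ by $N'$. Then $\fp^nN=0$ for some $n\geq1$, and
$\partial$ factors through $\Gamma/\fp^n\Gamma$. For every
$\fq\supseteq\fp$, units lift modulo $\fp^n\Gamma_\fq$, since this ideal lies
in the Jacobson radical. We may thus assume that $N$ is finite and that
$\fp^n\Gamma=0$. In particular $\Gamma_\fp$ is Artinian. Let $\fr$ be the
nilradical of $\Gamma$, choose $e$ with $\fr^e=0$, and let $K$ be the
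$A$-subalgebra $\ker\partial$.

Suppose first that all residue fields of $\Gamma_\fp$ equal $\kappa(\fp)$. A
derivation kills idempotents, so
\begin{equation}\label{eq:split}
 \Gamma_\fp=K_\fp+\fr_\fp.
\end{equation}
Put $\fr_i=\fr\cap\partial^{-1}(\fr^iN)$, an $A$-submodule of $\Gamma$.
Choose $\fq$ so general that \eqref{eq:inject} holds for the finite
$A$-modules
\[
 N/(\partial\fr_i+\fr^{i+1}N),\qquad 0\leq i<e.
\]
Let $\theta\in\fr^iN_\fq$ have image $\theta_\fp=\dlog u$ with
$u\in\Gamma_\fp^\times$. By \eqref{eq:split} we can write
$u=a(1+\varepsilon)$ with $a\in K_\fp$ and $\varepsilon\in\fr_\fp$. Then
$\partial\varepsilon=(1+\varepsilon)\theta_\fp$, and therefore
\[
 \varepsilon\in(\fr_i)_\fp,\qquad
 \theta_\fp\equiv\partial\varepsilon\pmod{\fr^{i+1}N_\fp}.
\]
By the choice of $\fq$, there is an $\varepsilon'\in(\fr_i)_\fq$ with
$\theta\equiv\partial\varepsilon'$ modulo $\fr^{i+1}N_\fq$. It follows that
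\[
 \theta-\dlog(1+\varepsilon')\in\fr^{i+1}N_\fq,
\]
and the image of this element in $N_\fp$ is again a logarithmic derivative.
Applying this step for $i=0,\dots,e-1$ proves the lemma in the present case.

In general, let $\kappa'$ be a finite normal extension of $\kappa(\fp)$ into
which all residue fields of $\Gamma_\fp$ embed. After shrinking $A$, there
is a finite free $A$-algebra $A'$ with $A'\otimes_A\kappa(\fp)=\kappa'$;
one successively adjoins roots of monic lifts of minimal polynomials. The
ideal $\fp'=\fp A'$ is the only prime over $\fp$. The first case applies to
$\Gamma\otimes_AA'$ and $N\otimes_AA'$, and its conclusion holds for all
$\fq'\supseteq\fp'$ avoiding some $h'\notin\fp'$. The image of $V(\fp',h')$
in $\Spec A$ is closed and does not contain $\fp$. Thus a general $\fq$ lies
under such a prime $\fq'$.

Let $\theta\in N_\fq$ become a logarithmic derivative at $\fp$. Then
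$\theta\otimes1=\dlog v'$ for a unit $v'$ of
$\Gamma_\fq\otimes_{A_\fq}A'_{\fq'}$. Consider the $K_\fq$-module
\[
 V=\{v\in\Gamma_\fq:\partial v=v\theta\}.
\]
By flatness and the quotient rule, $V\otimes_{A_\fq}A'_{\fq'}$ is free over
$K_\fq\otimes_{A_\fq}A'_{\fq'}$ with basis $v'$. Hence $V$ is invertible
over the semilocal ring $K_\fq$, and has a basis $v$. The element $v$ is a
unit of $\Gamma_\fq$, because it becomes one after a faithfully flat
extension. Thus $\theta=\dlog v$.
\end{proof}

We can now pass from a scheme to an infinitesimal thickening of it.

\begin{lemma}[Square-zero thickenings]\label{lem:thick}
Let $W$ be a separated $A$-scheme of finite type, and let $W_0\subseteq W$
be defined by a coherent ideal $\mathcal J$ with $\mathcal J^2=0$. Assume
that $\Gamma=H^0(W_0,\cO_{W_0})$ is finite over $A$ and that
$N=H^1(W,\mathcal J)$ is admissible. If $\fp$ controls $W_0$, then $\fp$
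controls $W$.
\end{lemma}

\begin{proof}
The ideal $\mathcal J$ is an $\cO_{W_0}$-module, so $N$ is a
$\Gamma$-module. If $u\in\Gamma$ has local lifts $u_\lambda$ to $\cO_W$, the
connecting map $\partial\colon\Gamma\to N$ sends $u$ to the class of
$(u_\mu-u_\lambda)$. This formula shows that $\partial$ is an $A$-linear
derivation. It also shows that $\dlog$ is the connecting map of
\[
 0\longrightarrow\mathcal J\xrightarrow{\,x\mapsto1+x\,}\cO_W^\times
 \longrightarrow\cO_{W_0}^\times\longrightarrow1.
\]
The formation of $\Gamma$, $N$ and $\partial$ commutes with localization.
Hence, compatibly for all $\fq\supseteq\fp$,
\[
 \ker\bigl(\Pic(W_\fq)\to\Pic((W_0)_\fq)\bigr)
 =N_\fq/\dlog\Gamma_\fq^\times.
\]
For general $\fq$, a line bundle on $W_\fq$ that is trivial on $W_\fp$ lies
in this kernel by hypothesis, and is then trivial by Lemma~\ref{lem:dlog}.
\end{proof}

To start the process we use Grothendieck's generic representability theorem
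\cite[XII, \S1]{SGA6}, \cite[Theorem~9.4.18.2]{Kleiman}. It states that for
a proper scheme over a Noetherian integral base, the fppf Picard functor is
represented, over a nonempty open subset of the base, by a disjoint union of
quasi-projective schemes.

\begin{proposition}[Proper schemes]\label{prop:proper}
If $W$ is proper over $A$ and $\fp^n\cO_W=0$ for some $n\geq1$, then $\fp$
controls $W$.
\end{proposition}

\begin{proof}
Let $n=1$. After shrinking $A$, the Picard functor of $W$ over $A/\fp$ is
represented by a separated scheme. A line bundle $L$ on $W_\fq$ defines a
section of this scheme over the domain $A_\fq/\fp A_\fq$. If $L$ is trivial
on $W_\fp$, this section is zero at the generic point, and so is zero. Then
$L$ becomes trivial after a faithfully flat extension of $A_\fq/\fp A_\fq$,
and Lemma~\ref{lem:tests}(i) applies. For $n\geq2$, use induction and
Lemma~\ref{lem:thick} with $\mathcal J=\fp^{n-1}\cO_W$. Its hypotheses hold
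because coherent cohomology on $W$ is finite and killed by $\fp^n$.
\end{proof}

\section{Generic prime sections}

In this section $A$ is an excellent normal domain, $\fp$ is a prime of
height at least two, and
\[
 W=\Spec A\setminus V(\fp).
\]
Normality gives $H^0(W,\cO_W)=A$. We shall prove that $\fp$ controls $W$. In
terms of modules this says that, for general $\fq$, a rank-one reflexive
$A_\fq$-module is free as soon as it is locally free on $W_\fq$ and free at
$\fp$.

In height two, resolution of surfaces reduces the claim to
Proposition~\ref{prop:proper}.

\begin{lemma}[Height two]\label{lem:two}
If $\htp\fp=2$, then $\fp$ controls $W$.
\end{lemma}

\begin{proof}
By Lipman's theorem \cite{Lipman78}, finitely many normalized blow-ups of
closed points resolve $\Spec A_\fp$. Their composite is the blow-up of an
ideal primary to $\fp A_\fp$; if $A_\fp$ is regular, we blow up its maximal
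ideal. Let $J\subseteq A$ be the contraction of this ideal and let $Y$ be
the blow-up of $J$. The singular locus of $Y$ is closed, and its image in
$\Spec A$ misses $\fp$. After shrinking $A$, the scheme $Y$ is regular.

Write $J\cO_Y=\cO_Y(-E)$. Then $Y\setminus E=W$ and $-E$ is ample. By
Serre's vanishing theorem there is an $n\geq1$ such that
\begin{equation}\label{eq:serre}
 H^1(E,\cO_E(-jE))=0\qquad(j\geq n).
\end{equation}
By Proposition~\ref{prop:proper}, the map
$\Pic((nE)_\fq)\to\Pic((nE)_\fp)$ is injective for general $\fq$. Fix such a
prime.

Let $L\in\Pic(W_\fq)$ be trivial on $W_\fp$, and extend it to a line bundle
$\widetilde L$ on the regular scheme $Y_\fq$. On $Y_\fp$ this extension is
given by a divisor supported on $E_\fp$. Subtracting the closure of that
divisor, we may assume that $\widetilde L$ is trivial on $Y_\fp$. It is then
trivial on $(nE)_\fq$, and by \eqref{eq:serre} on $(jE)_\fq$ for every $j$.
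Since $J\subseteq\fq$, Lemma~\ref{lem:tests}(ii) shows that $\widetilde L$
is trivial.
\end{proof}

In larger height we need two facts about cohomology on $W$. First, let
$\mathcal F$ be a coherent sheaf on $W$ such that $\Gamma=H^0(W,\mathcal F)$
is finite over $A$. Then $H^0_\fp(\Gamma)=H^1_\fp(\Gamma)=0$ and
$H^1(W,\mathcal F)=H^2_\fp(\Gamma)$. The spectral sequence
$\Ext^i_A(A/\fp,H^j_\fp(\Gamma))\Rightarrow\Ext^{i+j}_A(A/\fp,\Gamma)$ gives
\begin{equation}\label{eq:admissible}
 \Hom_A(A/\fp,H^1(W,\mathcal F))\cong\Ext^2_A(A/\fp,\Gamma),
\end{equation}
so $H^1(W,\mathcal F)$ is admissible.

Second, we use Grothendieck's finiteness theorem for excellent rings
\cite[\S\S9.5--9.6]{BS}. For a finite module $M$, it states that
$H^i_\fp(M)$ is finite if
\[
 i<\depth M_P+\htp(Q/P)
 \quad\text{for all primes }P\subset Q
 \text{ with }P\not\supseteq\fp\text{ and }Q\supseteq\fp.
\]
If $M$ is reflexive, then $\depth M_P\geq\min\{2,\htp P\}$, and by
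catenarity the right-hand side is at least $\min\{3,\htp Q\}$. Consequently
\begin{equation}\label{eq:finite}
 H^1(W,L)\text{ is finite for every }L\in\Pic(W)
 \qquad\text{if }\htp\fp\geq3.
\end{equation}
The same holds over $A_\fq$ for every $\fq\supseteq\fp$.

The next lemma takes the place of \cite[Lemma~2.2]{TNNVN}. The obstruction
module need not vanish here. Nakayama's lemma shows instead that it has an
annihilator that does not depend on the line bundle.

\begin{lemma}[Lifting from a section]\label{lem:lift}
Suppose that $\htp\fp\geq3$, and let $0\neq z\in\fp$. If $\fp$ controls the
divisor $H\subset W$ defined by $z$, then $\fp$ controls $W$.
\end{lemma}

\begin{proof}
By \eqref{eq:finite}, the module $G=H^1(W,\cO_W)$ is finite. It is therefore
killed by $g=z^e$ for some $e\geq1$. Let $H_j\subset W$ be defined by $z^j$.
The exact sequence
\[
 0\longrightarrow A/z^jA\longrightarrow H^0(H_j,\cO_{H_j})\longrightarrow G
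\]
shows that $H^0(H_j,\cO_{H_j})$ is finite. By \eqref{eq:admissible},
$H^1(H_j,\cO_{H_j})$ is admissible. The ideal of $H_j$ in $H_{j+1}$ has
square zero and is isomorphic to $\cO_H$. Thus $\fp$ controls every $H_j$,
by Lemma~\ref{lem:thick} and induction.

Put $N=H^1(H_{2e},\cO_{H_{2e}})$, and choose $\fq$ so general that both
\[
 \Pic((H_{2e})_\fq)\longrightarrow\Pic((H_{2e})_\fp)
 \qquad\text{and}\qquad N_\fq\longrightarrow N_\fp
\]
are injective. Let $L\in\Pic(W_\fq)$ be trivial on $W_\fp$. Then $L/g^2L$ is
a trivial line bundle on $(H_{2e})_\fq$. The module $C=H^1(W_\fq,L)$ is
finite by \eqref{eq:finite}, and multiplication by $g^2$ on $L$ gives an
embedding
\[
 C/g^2C\hookrightarrow H^1(W_\fq,L/g^2L)\cong N_\fq.
\]
Since $C_\fp\cong G_\fp$ is killed by $g$, the submodule $gC/g^2C$ maps to
zero in $N_\fp$, and so it is zero. Nakayama's lemma now gives
\[
 gC=0.
\]

Let $\delta_i\colon H^0(W_\fq,L/g^iL)\to C$ be the connecting map for
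multiplication by $g^i$. If $\sigma$ generates $L/g^2L$ and
$\overline\sigma$ is its reduction modulo $g$, then
$\delta_1(\overline\sigma)=g\,\delta_2(\sigma)=0$. Hence $\overline\sigma$
lifts to a section $s\in H^0(W_\fq,L)$, which has no zero on $H_\fq$.

If $s$ had a zero on $W_\fq$, it would vanish at a height-one prime $P$ of
$A_\fq$. A prime $Q$ minimal over $P+zA_\fq$ has height at most two, by the
principal ideal theorem and catenarity. It therefore does not contain $\fp$,
and it is a zero of $s$ on $H_\fq$. This contradiction shows that $s$
trivializes $L$.
\end{proof}

We now construct a section that serves for all line bundles at once. Choose
generators $a_1,\dots,a_r$ of $\fp$, and put
\begin{equation}\label{eq:generic}
 A'=A[t_1,\dots,t_r],\qquad \fp'=\fp A',\qquad z=a_1t_1+\dots+a_rt_r.
\end{equation}
Let $W'=\Spec A'\setminus V(\fp')$, and let $H\subset W'$ be defined by $z$.

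\begin{lemma}[The generic section]\label{lem:generic}
The projection $H\to W$ is a vector bundle of rank $r-1$, and $z$ is a prime
element of $A'$.
\end{lemma}

\begin{proof}
The open sets on which some $a_i$ is invertible cover $W$, and on each of
them the equation $z=0$ can be solved for $t_i$. This proves the first
assertion, and shows that $H$ is integral and normal. Since $A'$ is normal,
the associated primes of $A'/zA'$ have height one, and so they lie in $W'$.
Hence $A'/zA'$ embeds in the domain $H^0(H,\cO_H)$.
\end{proof}

\begin{proposition}[Freeness near a prime]\label{prop:control}
For every excellent normal domain $A$ and every prime $\fp$ of height
$c\geq2$, the prime $\fp$ controls $W=\Spec A\setminus V(\fp)$.
\end{proposition}

\begin{proof}
We use induction on $c$, the case $c=2$ being Lemma~\ref{lem:two}. Let
$c\geq3$, and keep the notation \eqref{eq:generic}. The ring $A'$ is an
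excellent normal domain and $\htp\fp'=c$.

We first show that $\fp'$ controls the $A'$-scheme $H$. Let $B$ be the
normalization of $A'/zA'$. It is an excellent normal domain, finite over
$A'$, and
\[
 H=\Spec B\setminus V(\fp B)
\]
because $H$ is normal. As $A'/zA'$ is universally catenary, every prime of
$B$ has the same height as its contraction to $A'/zA'$. Thus $V(\fp B)$ has
codimension at least two, and the primes $P_1,\dots,P_m$ of $B$ over $\fp'$
have height $c-1$. By induction $P_i$ controls $\Spec B\setminus V(P_i)$.
Let $h_i\in B\setminus P_i$ be an element as in the definition of control.

Let $Z\subset\Spec B$ be the union of the sets $V(P_i,h_i)$, the sets
$V(P_i+P_j)$ for $i\neq j$, and the irreducible components of $V(\fp B)$
other than the $V(P_i)$. This closed set contains no $P_i$. Its image in
$\Spec A'$ is therefore closed and does not contain $\fp'$. Take
$\fq'\supseteq\fp'$ outside that image.

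Let $L\in\Pic(H_{\fq'})$ be trivial on $H_{\fp'}$. Extend it to a rank-one
reflexive module $M$ over the semilocal ring $B\otimes_{A'}A'_{\fq'}$. Then
$M$ is free at every $P_i$. A maximal ideal $Q$ of this semilocal ring lies
over $\fq'$, hence in $V(\fp B)\setminus Z$. So $Q$ contains exactly one
$P_i$, it avoids $h_i$, and $V(\fp B_Q)=V(P_iB_Q)$. In particular, $M_Q$ is
locally free outside $V(P_i)$, and it is free by the choice of $h_i$. Thus
$M$ is invertible over a semilocal ring, and $L$ is trivial.

Lemma~\ref{lem:lift} now shows that $\fp'$ controls $W'$, say by means of a
polynomial $h'\notin\fp'$. Let $h\notin\fp$ be one of its coefficients. If
$\fq\supseteq\fp$ avoids $h$, then $\fq'=\fq A'$ avoids $h'$. A line bundle
on $W_\fq$ that is trivial on $W_\fp$ therefore becomes trivial after the
faithfully flat extension $A_\fq\to A'_{\fq'}$. By Lemma~\ref{lem:tests}(i)
it is trivial.
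\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centers}]
Suppose that there are infinitely many non-Cartier centers, and let $Z$ be a
minimal closed set containing infinitely many of them. Then $Z$ is
irreducible, and each of its nonempty open subsets contains infinitely many
centers. Let $\Spec A$ be an integral affine neighborhood of the generic
point $\fp$ of $Z$. The regular locus is open and contains no center, so
$A_\fp$ is singular and $\htp\fp\geq2$.

Choose a center $\fq\supsetneq\fp$ that is general in the sense of
Proposition~\ref{prop:control}. By definition, there is a rank-one reflexive
$A_\fq$-module that is not free but is locally free on the punctured
spectrum. It is locally free on $W_\fq$ and free at $\fp$, which contradicts
the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Both sets lie in the normal locus $X\subseteq\Spec R$, which is open. For a
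Weil divisor $D$ on $X$, let $Z(D)$ be its non-Cartier locus. By
Theorem~\ref{thm:centers}, only finitely many closed sets have the form
$Z(D)$. Every divisor on $\Spec\cO_{X,x}$ extends to $X$ by taking closures.
Hence the complements in $X$ of the two sets are
\[
 \bigcup_DZ(D)\qquad\text{and}\qquad\bigcup_D\bigcap_{n\geq1}Z(nD).
\]
Each union has finitely many distinct terms, and so is closed.
\end{proof}

\section{Rational singularities and class groups}

A two-dimensional normal local ring has a \emph{rational singularity} if
$H^1(Y,\cO_Y)=0$ for some resolution $Y$ of its spectrum. The vanishing then
holds for every resolution \cite[Proposition~1.2]{Lipman69}. We shall reduce
Theorem~\ref{thm:fg} to local rings of dimension at most three, prove the
same vanishing there, and deduce finite generation from it.

The reduction uses the generic section through the closed point. Restriction
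of divisor classes to hypersurfaces is studied in \cite{Lipman79,GW}; the
last paragraph of the proof below is the argument of
\cite[Lemma~2.2]{TNNVN}.

\begin{lemma}[Lowering the dimension]\label{lem:lower}
Let $(R,\fm)$ be a local ring of dimension $d\geq4$ whose spectrum satisfies
the hypotheses of Theorem~\ref{thm:fg}. Then $\Cl(R)$ embeds in the class
group of a local ring of dimension $d-1$ satisfying the same hypotheses.
\end{lemma}

\begin{proof}
Apply \eqref{eq:generic} with $A=R$ and $\fp=\fm$, and put $S=A'_{\fp'}$ and
$\overline S=S/zS$. The ring $\overline S$ is excellent and Cohen--Macaulay
of dimension $d-1\geq3$. By Lemma~\ref{lem:generic}, its local ring at a
nonmaximal prime $P$ is a localization of a polynomial ring over
$R_{\mathfrak a}$, where $\mathfrak a\neq\fm$ is the contraction of $P$. In
particular $\htp\mathfrak a\leq\htp P$, and $\overline S$ is normal by
Serre's criterion. If $\htp P=2$, then $R_{\mathfrak a}$ is regular or a
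rational surface singularity. Base change of a resolution shows that
$\overline S_P$ is rational too.

The regular part of the punctured spectrum of $R$ has an inverse image in
$\Spec\overline S$ whose complement has codimension at least two. Pulling
back line bundles between these open sets defines a homomorphism
$\Cl(R)\to\Cl(\overline S)$. Let $F$ be a rank-one reflexive module in its
kernel, and put $M=F\otimes_RS$ and $\overline M=M/zM$. By flatness,
$\overline M$ is reflexive on the punctured spectrum of $\overline S$. Also
$\depth\overline M=\depth F-1\geq1$. Therefore $\overline M$ embeds in its
double dual $\overline S$ with cokernel of finite length.

Since $\depth\overline S\geq3$ and $z$ is regular on $M$ and $S$, we obtain
\[
 \Ext^1_S(M,\overline S)\cong
 \Ext^1_{\overline S}(\overline M,\overline S)=0.
\]
So $z$ acts surjectively on $\Ext^1_S(M,S)$, which vanishes by Nakayama's
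lemma. It follows that
\[
 \Hom_S(M,S)\otimes_S\overline S\cong
 \Hom_{\overline S}(\overline M,\overline S)\cong\overline S.
\]
The dual of $M$ is thus cyclic and torsion-free, hence free. Then $M$ is
free, and so is $F$ by faithful flatness.
\end{proof}

By the work of Cossart and Piltant \cite{CP}, in the form given in
\cite[Proposition~2.14]{BMP}, the spectrum of a three-dimensional excellent
local domain has a projective resolution whose closed fiber is supported on
a divisor. The following vanishing is of a familiar kind; its first step is
a case of Fujita's lemma \cite[Lemma~1-3-2]{KMM}, which we reprove in the
present setting.

\begin{lemma}[Vanishing in dimension three]\label{lem:vanish}
Let $(R,\fm)$ be a three-dimensional local ring whose spectrum satisfies the
hypotheses of Theorem~\ref{thm:fg}, and let $\pi\colon Y\to\Spec R$ be such
a resolution. Then $H^1(Y,\cO_Y)=0$.
\end{lemma}

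\begin{proof}
Let $E=\sum E_i$ be the reduced closed fiber; the $E_i$ are integral
projective surfaces. Write $Y$ as the blow-up of an ideal $J$. Multiplying
$J$ by a nonzero element of $\fm$, we may assume that $J\subseteq\fm$. Then
$J\cO_Y=\cO_Y(-G)$, where $G$ is effective, $-G$ is ample, and each $E_i$
has a coefficient $g_i>0$ in $G$.

We claim that $H^0(D,\cO_D(D))=0$ for every effective divisor
$D=\sum d_iE_i$. If $D\neq0$, choose $i$ maximizing $d_i/g_i$. The divisor
$d_iG-g_iD$ is effective and does not contain $E_i$. A nonzero section of
$\cO_{E_i}(D)$ would therefore give a nonzero section of the anti-ample
bundle $\cO_{E_i}(d_iG)$, which is impossible. The claim follows by
induction on $\sum d_j$ from
\[
 0\longrightarrow\cO_{D-E_i}(D-E_i)\longrightarrow\cO_D(D)
 \longrightarrow\cO_{E_i}(D)\longrightarrow0.
\]

Consequently $H^1(Y,\cO_Y)$ embeds in
$\varinjlim_nH^1(Y,\cO_Y(nE))=H^1(Y\setminus E,\cO_Y)$. Over the punctured
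spectrum $U$ of $R$, normality gives $\pi_*\cO_Y=\cO_U$ and rationality
gives $R^1\pi_*\cO_Y=0$. Hence
\[
 H^1(Y\setminus E,\cO_Y)=H^1(U,\cO_U)=H^2_\fm(R)=0.\qedhere
\]
\end{proof}

It remains to turn this vanishing into finite generation. Boutot
\cite{Boutot} and Lipman \cite{Lipman76} approach such questions by putting
scheme structures on Picard groups. We work directly with families, which
lets us treat all characteristics together.

In the next two lemmas, $(S,\fm,k)$ is a Noetherian local ring with $k$
algebraically closed, and $Y$ is a proper $S$-scheme. Put $S_j=S/\fm^j$,
$Y_j=Y\otimes_SS_j$ and $I=\fm\cO_Y$. A \emph{family of level $j$} is a
smooth affine $S_j$-scheme $T$, not necessarily connected, together with a
line bundle $\cL$ on $Y_j\times_{S_j}T$. Its \emph{members} are the bundles
$\cL_\tau\in\Pic(Y_j)$ for $\tau\in T(S_j)$. Let $\Pic^0(Y)$ be the group of
line bundles whose restriction to $Y_1$ lies in the identity component of
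the Picard scheme of $Y_1$.

\begin{lemma}[Boundedness]\label{lem:bounded}
For every $j\geq1$, there is a family of level $j$ whose members include
$L|_{Y_j}$ for all $L\in\Pic^0(Y)$.
\end{lemma}

\begin{proof}
The identity component of the Picard scheme of $Y_1$ is of finite type, and
its tautological class is given by a line bundle after a covering of finite
type. Stratifying that covering by smooth affine varieties gives the case
$j=1$.

Suppose that $(T,\cL)$ works at level $j$, and lift $T$ to a smooth affine
$S_{j+1}$-scheme $\widetilde T$. The obstruction to extending $\cL$ to
$Y_{j+1}\times\widetilde T$ is an element
\[
 o\in H^2(Y_1,I^j/I^{j+1})\otimes_k\cO(T_k),
\]
compatible with pullback to flat affine $S_{j+1}$-schemes. Let
$Z\subseteq T_k$ be its reduced zero locus.

We construct a smooth affine $S_{j+1}$-scheme $T'$ over $\widetilde T$ such
that $T'_k$ maps into $Z$, and such that every point of
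$\widetilde T(S_{j+1})$ with reduction in $Z$ lifts to $T'$. Cover $Z$ by
finitely many smooth affine locally closed subvarieties $Z_\nu$, each lying
in an open subset of $\widetilde T$ that has an \'etale map $x$ to some
$\mathbb A^s$. Lift $Z_\nu$ to a smooth affine $S_{j+1}$-scheme
$\widetilde Z_\nu$, and lift its inclusion to
$\iota\colon\widetilde Z_\nu\to\widetilde T$. If $b_1,\dots,b_l$ generate
$\fm$, the map
\[
 \widetilde Z_\nu\times(\mathbb A^s)^l\longrightarrow\mathbb A^s,\qquad
 (w,v_1,\dots,v_l)\longmapsto x(\iota(w))+\sum_ib_iv_i,
\]
lifts uniquely through $x$ to a map into $\widetilde T$ that agrees with
$\iota$ modulo $\fm$. Suppose that $\tau\in\widetilde T(S_{j+1})$ reduces to
a point of $Z_\nu$. Lift that point to $w\in\widetilde Z_\nu(S_{j+1})$, and
solve $x(\tau)-x(\iota(w))=\sum b_iv_i$. Since $x$ is \'etale, $(w,v)$ maps
to $\tau$. We take for $T'$ the disjoint union of these schemes.

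The obstruction vanishes on $T'$, so the pullback of $\cL$ extends to a line
bundle $\cL'$ on $Y_{j+1}\times T'$. Let $L\in\Pic^0(Y)$, and write
$L|_{Y_j}\cong\cL_\tau$. This bundle extends to $Y_{j+1}$, so a lift of
$\tau$ to $\widetilde T(S_{j+1})$ has reduction in $Z$, and comes from a
point $\tau'$ of $T'$. The bundles $L|_{Y_{j+1}}$ and $\cL'_{\tau'}$ differ
by a class in $H^1(Y_1,I^j/I^{j+1})$. Choose cocycles $\xi_1,\dots,\xi_h$
representing a basis of this vector space. The required family is
$T'\times\mathbb A^h$, with $\cL'$ twisted by the cocycle
$1+\sum y_i\xi_i$, where the $y_i$ are the coordinates of $\mathbb A^h$.
\end{proof}

When $H^1(Y,\cO_Y)$ vanishes, these families are locally constant after
truncation.

\begin{lemma}[Rigidity]\label{lem:rigid}
If $H^1(Y,\cO_Y)=0$, there is an $n\geq1$ with the following properties:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Pic(Y)\to\Pic(Y_n)$ is injective;
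\item the members of any family of level $2n$ have only finitely many images
in $\Pic(Y_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $\bigoplus_{a\geq0}H^i(Y,I^a)$ is finite over the Rees algebra
$\bigoplus_{a\geq0}\fm^a$ \cite[III, 3.3.2]{EGA}. The kernels $K^i_a$ of
$H^i(Y,I^a)\to H^i(Y,\cO_Y)$ form a graded submodule. So there is a
$c\geq0$ with $K^i_{a+c}=\fm^a\cdot K^i_c$ for $i=1,2$ and all $a\geq0$. For
$f\in\fm^a$, the composite $I^c\xrightarrow{f}I^{a+c}\subseteq I^a$ factors
through $I^c\subseteq\cO_Y$. Hence $K^i_{a+c}$ maps to zero in
$H^i(Y,I^a)$.

With the convention $I^a=\cO_Y$ for $a\leq0$, it follows that
\begin{equation}\label{eq:uniform}
 H^1(Y,I^a/I^b)\longrightarrow H^1(Y,I^{a-c}/I^{b-c})
 \quad\text{is zero for }a\geq0,\ b\geq a+c.
\end{equation}
Indeed, the boundary of a class on the left lies in $K^2_b$ and so dies in
$H^2(Y,I^{b-c})$. The image of the class in $H^1(Y,I^a/I^{b-c})$ thus comes
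from $H^1(Y,I^a)=K^1_a$, which dies in $H^1(Y,I^{a-c})$.

Put $n=2c+1$. Suppose that $L\in\Pic(Y)$ is trivial on $Y_a$ for some
$a\geq n$. Then $L|_{Y_{2a}}$ comes from a class in $H^1(Y,I^a/I^{2a})$. By
\eqref{eq:uniform} this class dies in $H^1(Y,I^{a-c}/I^{2a-2c})$. The ideal
$I^{a-c}/I^{2a-2c}$ has square zero, so $L$ is trivial on $Y_{2a-2c}$. As
$2a-2c>a$, induction and Lemma~\ref{lem:tests}(ii) prove (i).

Let $(T,\cL)$ be a family of level $2n$, and let $\tau\in T(S_{2n})$. Since
$T$ is Noetherian, it suffices for (ii) to find a neighborhood of $\tau$
whose members all have the same restriction to $Y_n$. After twisting, we may
assume that $\cL_\tau$ is trivial. The infinitesimal neighborhoods of $\tau$
have coordinate rings $S_{2n}[t_1,\dots,t_s]/(t)^j$. Over such a ring, and
for a finite affine cover of $Y$, the bundle $\cL$ is given by a cocycle
\[
 \gamma=1+\sum_{0<|\alpha|<j}\gamma_\alpha t^\alpha,
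\]
where the $\gamma_\alpha$ are \v Cech $1$-cochains of $\cO_{Y_{2n}}$.

Suppose that $\gamma_\alpha\equiv0$ modulo $\fm^n$ for $0<|\alpha|<i$.
Products of two such coefficients vanish. The cocycle identity for $\gamma$
therefore says that each $\gamma_\alpha$ with $|\alpha|=i$ is an additive
cocycle. By \eqref{eq:uniform} with $a=0$ and $b=2n$, it is congruent modulo
$\fm^n$ to a coboundary $d\beta_\alpha$. Divide $\gamma$ by the coboundary
of $1+\sum_{|\alpha|=i}\beta_\alpha t^\alpha$. This leaves the coefficients
of degree less than $i$ unchanged and makes those of degree $i$ vanish
modulo $\fm^n$. By induction on $i$, we reach $\gamma\equiv1$ modulo
$\fm^n$.

Thus $\cL$ modulo $\fm^n$ is trivial over every infinitesimal neighborhood
of $\tau$. By Lemma~\ref{lem:tests}(ii) it is trivial over the local ring of
$T\otimes S_n$ at $\tau$, and hence over a neighborhood of $\tau$.
\end{proof}

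\begin{proposition}[Finite generation of Picard groups]\label{prop:pic}
Let $Y$ be a proper scheme over a Noetherian local ring $S$. If
$H^1(Y,\cO_Y)=0$, then $\Pic(Y)$ is finitely generated.
\end{proposition}

\begin{proof}
The ring $S$ has a faithfully flat Noetherian local extension with
algebraically closed residue field \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}.
By flat base change and Lemma~\ref{lem:tests}(i), we may replace $S$ by this
extension. Lemma~\ref{lem:rigid}, applied to the family of level $2n$ from
Lemma~\ref{lem:bounded}, shows that $\Pic^0(Y)$ is finite. The quotient
$\Pic(Y)/\Pic^0(Y)$ embeds in the N\'eron--Severi group of $Y_1$. That group
is finitely generated for every proper scheme over an algebraically closed
field \cite[XIII, 5.1]{SGA6}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
A Weil divisor that is Cartier at every non-Cartier center is Cartier.
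By Theorem~\ref{thm:centers}, the group $\Cl(X)/\Pic(X)$ therefore embeds in
a finite product of groups $\Cl(\cO_{X,x})$. So we may assume that
$X=\Spec R$ with $R$ local, and by Lemma~\ref{lem:lower} that
$\dim R\leq3$. If $\dim R\leq1$, then $\Cl(R)=0$. Otherwise there is a
resolution $Y\to X$ with $H^1(Y,\cO_Y)=0$, by hypothesis in dimension two
and by Lemma~\ref{lem:vanish} in dimension three. It is an isomorphism
outside a closed subset of $X$ of codimension at least two, so $\Cl(R)$ is a
quotient of $\Cl(Y)=\Pic(Y)$. This group is finitely generated by
Proposition~\ref{prop:pic}.
\end{proof}

\end{document}
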